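\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand\C{\mathbb{C}}
\newcommand\Sy{\mathbb{S}}
\newcommand\B{\mathcal{B}}
\newcommand\Y{\mathcal{Y}}
\newcommand\LL{\mathcal{L}}
\newcommand\id{\mathrm{Id}}
\newcommand\IC{\mathrm{IC}}
\newcommand\Tor{\mathrm{Tor}}
\newcommand\EE{\mathsf{E}}
\newcommand\FF{\mathsf{F}}
\allowdisplaybreaks

\begin{document}
\title{Infinitely Related Nichols Algebras of Symmetric Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\geq 7$, the Nichols algebra of the transpositions of $\Sy_n$, whose quadratic cover is the Fomin--Kirillov algebra, is not finitely presented. Infinitely many relations are still missing after all primitive elements of degree at least two in the tensor bialgebra have been factored out. The proof rests on an action of $\mathfrak{sl}_2$ on the space of minimal relations.
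\end{abstract}

\maketitle

\section*{Introduction}

In a braided category such as that of Yetter--Drinfeld modules over a group, the tensor bialgebra functor $\mathbf{T}$ is left adjoint to the functor $\mathbf{P}$ of primitive elements. Ardizzoni and Menini \cite[Section 4]{AM1} showed that $\mathbf{T}$ is heavily separable: the projection $\boldsymbol{\gamma}:\mathbf{PT}\to\id$ onto degree one is an augmentation of the monad $\mathbf{PT}$. The kernel of $\boldsymbol{\gamma}V$ consists of relations of the Nichols algebra $\B(V)$. Factoring it out is the first step of an iteration which converges to $\B(V)$. The number of steps is Kharchenko's combinatorial rank, whose link with the augmentation is developed in \cite{AM2}. One would like to know how many relations survive the first step, and whether $\B(V)$ can be defined by finitely many relations at all.

Over non-abelian groups, the best known instance of this problem is the Nichols algebra $\B_n$ of the transpositions of $\Sy_n$. Up to a twist, its quadratic cover is the algebra introduced by Fomin and Kirillov \cite{FK} for Schubert calculus. It is quadratic for $n\leq5$, and Milinski and Schneider \cite{MS} conjectured that this holds for every $n$. Recently $\B_n$ was shown to be infinite-dimensional for $n\geq6$ in \cite{A+}, and Zhang \cite{Zh} disproved the conjecture by finding a primitive element of degree $14$ in the Fomin--Kirillov algebra for $n=6$. This leaves open the possibility that finitely many further relations suffice. We prove that they do not: \emph{for $n\geq7$ the algebra $\B_n$ is not finitely presented, and even the kernel of $\mathbf{T}V/(\ker\boldsymbol{\gamma}V)\to\B_n$ is not finitely generated.} The only case we leave undecided is $n=6$.

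Section \ref{sec:1} introduces the space $Q$ of minimal relations. In Section \ref{sec:2} we apply the theory of weights to the perverse sheaves that Kapranov and Schechtman \cite{KS} attach to a graded bialgebra. The outcome, Theorem \ref{thm:pure}, is that the minimal relations of degree $m$ can be chosen so that their coproducts involve no minimal relation of degree $m-1$. In Section \ref{sec:3} we construct a derivation of degree $2$ and a coderivation of degree $-2$ of $\B_n$, and in Proposition \ref{pro:comm} we compute their commutator.

Section \ref{sec:4} combines these ingredients. Theorem \ref{thm:sl2} gives an action of $\mathfrak{sl}_2$ on the non-quadratic relations, which degenerates to an action of the Heisenberg algebra at $n=6$. Thus one relation produces infinitely many, and the main result follows as Theorem \ref{thm:main}. Corollary \ref{coro:weyl} extends it to all irreducible Weyl groups of rank at least seven.

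In Section \ref{sec:5} we obtain relations from holomorphic forms on Hurwitz spaces. A canonical form on the moduli space $\overline{\mathcal{M}}_{10,10}$ then yields minimal relations of $\B_n$, $n\geq11$, in every odd degree $d\geq39$ (Theorem \ref{thm:odd}). For these $n$ the main result is therefore independent of \cite{Zh}.

\section{Relations and primitive elements}\label{sec:1}

This section fixes notation and locates the relations of small degree. The ground field is $\C$ and $n\geq3$.

Let $\Y$ be the semisimple category of finite-dimensional Yetter--Drinfeld modules over $\Sy_n$. Its braiding is $c(u\otimes v)=g\cdot v\otimes u$, for $u$ of group degree $g$. The word \emph{morphism} refers to linear maps which preserve the action and the group degree. For $U\in\Y$, let $C(U)$ be the quantum shuffle algebra, with the deconcatenation coproduct. The quantum symmetrizers $\mathfrak{S}_d$ form a bialgebra map $\mathbf{T}U\to C(U)$, whose image is $\B(U)$. We write $\Delta_{i,j}$ for the component of bidegree $(i,j)$ of a coproduct.

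Let $X$ be the set of transpositions and $N=\binom n2$. The simple object $V\in\Y$ has a basis $(x_a)_{a\in X}$, where $x_a$ has group degree $a$ and
\begin{equation*}
g\cdot x_a=\mathrm{sgn}(g)\,x_{gag^{-1}}.
\end{equation*}
Thus $-c$ permutes the basis of $V\otimes V$ by the Hurwitz move $(a,b)\mapsto(aba^{-1},a)$. Put $T=\mathbf{T}V$ and $\B=\B_n=\B(V)=T/I$. Note that $\ker\boldsymbol{\gamma}V=\bigoplus_{d\geq2}(\mathbf{P}T)_d\subseteq I$.

\begin{definition}
Set $D=VI+IV$. The space of \textbf{minimal relations} is $Q=I/D$. We also set $\overline{Q}=I/(D+\ker\boldsymbol{\gamma}V)$.
\end{definition}

We have $Q\cong\Tor_2^{\B}(\C,\C)$, and $\B$ is finitely presented if and only if $\dim Q<\infty$. Likewise, the kernel of $T/(\ker\boldsymbol{\gamma}V)\to\B$ is a finitely generated ideal if and only if $\dim\overline{Q}<\infty$.

\begin{remark}\label{rem:twist}
The Fomin--Kirillov algebra is the quadratic cover of $\B(V')$, where $V'$ is spanned by $x_{ij}=-x_{ji}$, of group degree $(i\,j)$, with $g\cdot x_{ij}=x_{g(i)g(j)}$. By \cite[Theorem 3.8]{Ve}, for $n\geq4$ the braidings of $V$ and $V'$ differ by the twist by a $2$-cocycle of $\Sy_n$. Twisting is a braided monoidal equivalence, so it preserves the dimensions of $Q_d$ and $\overline{Q}_d$. Our results on these dimensions hold for $V'$ as well.
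\end{remark}

We use the fact that $\B_n$ is quadratic for $n\leq5$. It is due to Milinski and Schneider for $n\leq4$ and to Gra\~na for $n=5$, see \cite[Theorem 2.4]{GG}.

\begin{lemma}\label{lem:support}
For $d\geq3$ we have $Q_d=\bigoplus_bQ_d^b$, where $b$ runs over the subsets of $\{1,\dots,n\}$ with $6\leq|b|\leq d+1$. Here $Q_d^b$ is represented by combinations of words whose letters generate the symmetric group of $b$, and it does not depend on $n$. The same holds for $\overline{Q}_d$. In particular $Q_3=Q_4=0$, and every group degree occurring in $Q_5$ is a $6$-cycle.
\end{lemma}

\begin{proof}
Attach to a word $x_{a_1}\cdots x_{a_d}$ the partition of $\{1,\dots,n\}$ into orbits of $\langle a_1,\dots,a_d\rangle$. Hurwitz moves preserve it, and the partition of a product is the join of the partitions of the factors. Hence $I$, $D$ and $\mathbf{P}T$ decompose according to partitions. The component of a partition with non-trivial blocks $b_1,\dots,b_k$ can be computed in $\mathbf{T}(V_{b_1}\oplus\dots\oplus V_{b_k})$, where $V_b$ is spanned by the transpositions of $b$.

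Since $c^2=\id$ on $V_{b_i}\otimes V_{b_j}$ for $i\neq j$, the Nichols algebra of this sum is the braided tensor product of the $\B(V_{b_i})$, see \cite[Theorem 2.2]{Gr}. It is presented by the relations of the factors together with quadratic ones. So a non-zero component of $Q_d$ has $k=1$ and $|b_1|\geq6$. Finally, a connected graph with at most $d$ edges has at most $d+1$ vertices, and the product of the edges of a tree is a cycle through all its vertices.
\end{proof}

Let $E=T/(I_2)$ be the quadratic cover, $J=\ker(E\to\B)$ and $J'=VJ+JV$. Then $J_d/J'_d=Q_d$ for $d\geq3$, and Lemma \ref{lem:support} gives
\begin{equation}\label{form:low}
J_d=0\qquad\text{for }d\leq4.
\end{equation}

\section{Relations of consecutive degrees}\label{sec:2}

Here we compare $Q_m$ with $Q_{m-1}$ by geometric means. Let $\Sigma_d=\mathrm{Sym}^d(\C)$, stratified by the multiplicities of the points. Let $j$ be the inclusion of the open stratum, and let $\mathcal{V}_d$ be the local system on it with fibre $V^{\otimes d}$, on which the braid generators act by $-c_i$. Put $\IC_d=j_{!*}(\mathcal{V}_d[d])$. We need the following part of \cite[Theorems 3.3.1 and 3.3.3]{KS}.

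\begin{theorem}[Kapranov--Schechtman]\label{thm:KS}
There are functors $\LL_d$, $d\geq1$, from connected graded bialgebras in $\Y$ to $\Y$-valued perverse sheaves on $\Sigma_d$, constructible for the above stratification, with the following properties. The identifications are natural in the bialgebra $A$.
\begin{enumerate}
\item Near a divisor $\sum_id_ip_i$, with the $p_i$ distinct, $\LL_d(A)$ is the external tensor product of the $\LL_{d_i}(A)$.
\item The stalk and the costalk of $\LL_d(A)$ at $0$ are the degree $d$ parts of the bar and of the cobar complex of $A$. In particular
\begin{equation*}
H^{-i}(\LL_d(A))_0=\Tor_i^A(\C,\C)_d,\qquad H^1_{\{0\}}(\LL_d(A))=(\mathbf{P}A)_d.
\end{equation*}
\item The map $\LL_d(T)\to\LL_d(\B)$ is the canonical epimorphism $j_!\mathcal{V}_d[d]\to\IC_d$.
\end{enumerate}
\end{theorem}

The local system $\mathcal{V}_d$ is the direct image of the constant sheaf under a finite \'etale cover, the Hurwitz space with fibre $X^d$. So $\IC_d$ underlies a pure Hodge module of weight $d$. The connection between Hurwitz spaces and quantum shuffle algebras is due to \cite{ETW}, and its arithmetic side is pursued for Nichols algebras in \cite{Ch}.

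We use the formalism of weights of \cite{BBD,Sa}. Pull-backs preserve upper bounds on weights and direct images preserve lower bounds. Moreover, if $k$ is an affine locally closed embedding and $\mathcal{F}$ is a pure Hodge module of weight $w$, then
\begin{equation}\label{form:weights}
\ker(k_!\mathcal{F}\to k_{!*}\mathcal{F})\text{ has weights}<w,\qquad Rk_*\mathcal{F}/k_{!*}\mathcal{F}\text{ has weights}>w.
\end{equation}
The strata are stable under dilations, so that
\begin{equation}\label{form:contract}
H^i(\Sigma_d,\IC_d)\cong H^i(\IC_d)_0.
\end{equation}
The left side has weights $\geq d+i$ and the right side has weights $\leq d+i$. Hence both are pure of weight $d+i$; this is the classical proof of pointwise purity.

\begin{theorem}\label{thm:pure}
Let $m\geq4$ and
\begin{equation*}
K=\{u\in I_m\mid \Delta_{1,m-1}u\in V\otimes D_{m-1},\ \Delta_{m-1,1}u\in D_{m-1}\otimes V\}.
\end{equation*}
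Then $I_m=K+D_m$.
\end{theorem}

\begin{proof}
The ideal generated by $I_2,\dots,I_{m-2}$ is a biideal with degree $m-1$ part $D_{m-1}$. Thus its degree $m$ part lies in $K$. Adding $K$ to the generators, we get a biideal with degree $m$ part $K$. Let $A$ be the quotient of $T$ by it. Then $A\to\B$ is bijective in degrees $\leq m-2$. Moreover $(\mathbf{P}A)_m=0$, since a lift of a primitive element of degree $m$ lies in $I_m$ and therefore in $K$. We must show that $\Tor_2^A(\C,\C)_m\to\Tor_2^{\B}(\C,\C)_m$ is onto.

The epimorphism $\LL_m(T)\to\IC_m$ factors through $\LL_m(A)$. Set
\begin{equation*}
\mathcal{K}=\ker(\LL_m(T)\to\IC_m),\qquad\mathcal{G}=\ker(\LL_m(A)\to\IC_m),
\end{equation*}
and let $\alpha:\mathcal{K}\to\mathcal{G}$ be the induced map. There is an exact sequence
\begin{equation*}
\Tor_2^A(\C,\C)_m\to\Tor_2^{\B}(\C,\C)_m\to H^{-1}(\mathcal{G})_0,
\end{equation*}
whose second map factors through $H^{-1}(\alpha)_0$. It suffices to prove $H^{-1}(\alpha)_0=0$.

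Let $k:Z\to\Sigma_m$ be the stratum of type $(m-1,1)$ and let $Z_0$ be the stratum of type $(m)$. Then $Z\cong\C\times\C^\times$ and $Z_0\cong\C$. By Theorem \ref{thm:KS}, $\mathcal{G}$ is supported on $Z\cup Z_0$, so $k^*\mathcal{G}=\mathcal{E}'[2]$ for a local system $\mathcal{E}'$. The kernel of $\mathcal{G}\to Rk_*\mathcal{E}'[2]$ is a perverse subsheaf of $\LL_m(A)$ which is supported on $Z_0$ and constant along it. It vanishes because $H^1_{\{0\}}(\LL_m(A))=(\mathbf{P}A)_m=0$. Hence $\mathcal{G}\subseteq Rk_*\mathcal{E}'[2]$.

The complex $k^*\mathcal{K}$ lies in degrees $\leq-2$. Put
\begin{equation*}
\mathcal{E}=H^{-2}(k^*\mathcal{K})=H^{-3}(k^*\IC_m).
\end{equation*}
Near a point of $Z$, the cover defining $\mathcal{V}_m$ is the product of the cover defining $\mathcal{V}_{m-1}$ and a trivial cover of a disc. So the fibre of $\mathcal{E}$ is $H^{-2}(\IC_{m-1})_0\otimes V$, which is pure of weight $m-3$ by \eqref{form:contract}. Thus $\mathcal{E}[2]$ is pure of weight $m-1$.

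The truncation $k^*\mathcal{K}\to\mathcal{E}[2]$ is adjoint to a map of mixed Hodge modules $\mathcal{K}\to Rk_*\mathcal{E}[2]$, which is onto over $Z$. By \eqref{form:weights}, $\mathcal{K}$ has weights $\leq m-1$, and so the image of this map is exactly $k_{!*}\mathcal{E}[2]$. By adjunction, the composite $\mathcal{K}\to\mathcal{G}\subseteq Rk_*\mathcal{E}'[2]$ factors through this map. Therefore $\alpha$ factors through $k_{!*}\mathcal{E}[2]$. An intermediate extension has no cohomology in degree $-1$ along the one-dimensional stratum $Z_0$, and so $H^{-1}(\alpha)_0=0$.
\end{proof}

\section{A derivation and a coderivation}\label{sec:3}

This section is purely algebraic. The derivation below is the commutator with a divided power, in analogy with the action of Lusztig's divided powers on a small quantum group \cite{Lu}.

Fix a simple object $W\in\Y$ and put $U=V\oplus W$. Set $\zeta=\sum_ax_a\otimes x_a$. It spans a trivial object of $\Y$, and $c\zeta=-\zeta$.

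Let $R$ be one of the graded bialgebras $\mathbf{T}U$, $C(U)$, $T$, $E$, $\B$, and let $\pi:R\to V$ be the projection. Define the skew derivations $\ell_a,r_a$ by
\begin{equation*}
(\pi\otimes\id)\Delta u=\sum_ax_a\otimes\ell_a(u),\qquad(\id\otimes\pi)\Delta u=\sum_ar_a(u)\otimes x_a,
\end{equation*}
and extend $\ell_{x_a}:=\ell_a$ linearly to $\ell_y$, $y\in V$. In the formulas below $u$ has group degree $g$. We have
\begin{equation}\label{form:leibniz}
\ell_y(uv)=\ell_y(u)v+u\,\ell_{g^{-1}\cdot y}(v),\qquad r_a(uv)=u\,r_a(v)+r_a(u)(a\cdot v).
\end{equation}

Let $\hat\zeta$ denote $\zeta$ regarded as an element of degree two of $C(U)$. Then $\Delta\hat\zeta=\hat\zeta\otimes1+\zeta+1\otimes\hat\zeta$. Hence the derivation $e(u)=\hat\zeta u-u\hat\zeta$ of $C(U)$ is a morphism satisfying
\begin{equation}\label{form:Deltae}
\Delta e(u)=(e\otimes\id+\id\otimes e)\Delta u+\zeta\,\Delta(u)-\Delta(u)\,\zeta.
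\end{equation}
Consequently the commutators $\ell'_y=\ell_ye-e\ell_y$ and $r'_a=r_ae-er_a$ are given by
\begin{equation}\label{form:prime}
\ell'_y(u)=yu-u(g^{-1}\cdot y),\qquad r'_a(u)=x_a(a\cdot u)-ux_a.
\end{equation}

Dually, let $\beta:\mathbf{T}U\to\C$ be the morphism with $\beta(x_a\otimes x_b)=\delta_{a,b}$ which vanishes on all the other tensor products of copies of $V$ and $W$. Then
\begin{equation*}
f=(\id\otimes\beta-\beta\otimes\id)\Delta
\end{equation*}
is a coderivation of $\mathbf{T}U$ of degree $-2$. It vanishes in degrees $\leq2$ and on primitive elements. Multiplicativity of $\Delta$ and $a\cdot x_a=-x_a$ give
\begin{gather}
f(uv)=f(u)v+uf(v)+\Omega(u,v),\label{form:fprod}\\
\Omega(u,v):=\sum_ar_a(u)(a\cdot r_a(v))+\sum_a\ell_a(u)\,\ell_{g^{-1}\cdot x_a}(v).\notag
\end{gather}

\begin{lemma}\label{lem:three}
The following assertions hold.
\begin{enumerate}
\item $e(U)\subseteq\B(U)_3$.
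\item The map $f:U^{\otimes3}\to U$ factors through $\B(U)_3$.
\item The composite $fe$ acts on $V$ as $n-2$, and on $W$ as a real scalar $\mu(W)$ with $0\leq\mu(W)\leq2N$. Moreover $\mu(W)=0$ if and only if $W$ is the trivial object.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an invariant Hermitian product on $U$ such that the $x_a$ are orthonormal, $V\perp W$, and different group degrees are orthogonal. The operators $s_i=-c_i$ on $U^{\otimes3}$ are unitary. Put $\tau=s_1s_2$ and $\omega=s_1s_2s_1$.

Let $u\in U$ and $y=\zeta\otimes u$, and let $Y$ be the braid group submodule generated by $y$. Since $\zeta$ spans a trivial object, we have
\begin{equation*}
s_1y=y,\qquad\tau y=\omega y=u\otimes\zeta,\qquad c_2c_1(u\otimes\zeta)=y.
\end{equation*}
So the central element $\omega^2=\tau^3$ fixes $y$ and acts trivially on $Y$. On $Y$ we get $s_1=\tau^2\omega$ and $s_2=\omega\tau^2$. Consider the orthogonal projections $p=\frac13(1+\tau+\tau^2)$ and $q=\frac12(1-\omega)$ of $Y$, and the projection $p_0$ onto the braid invariants. For $z\in qY$ we have $\omega z=-z$, so that
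\begin{equation*}
\mathfrak{S}_3z=(1-\tau^2\omega-\omega\tau^2+\tau+\omega\tau\omega-\omega)z=6qpz.
\end{equation*}
On the other hand, using $q(1+\tau)y=q(1+\omega)y=0$, we compute
\begin{align*}
e(u)&=(1+c_2+c_1c_2)y-(1+c_1+c_2c_1)(u\otimes\zeta)\\
&=(c_2-c_2^{-1})y=(1-\omega)\tau^2y=6qpy.
\end{align*}
A vector of $pY$ is orthogonal to $pqY$ if and only if it is fixed by $\omega$. Thus $pY=pqY\oplus p_0Y$, and there is $z\in qY$ with $py=pz+p_0y$. Then $e(u)=\mathfrak{S}_3z$, which proves (1).

For $t\in U^{\otimes3}$ we have
\begin{align*}
\langle f(t),u\rangle&=\langle(1+c_1+c_1c_2)t,u\otimes\zeta\rangle-\langle(1+c_2+c_2c_1)t,y\rangle\\
&=\langle t,(c_2-c_2^{-1})y\rangle=\langle t,\mathfrak{S}_3z\rangle.
\end{align*}
The adjoint of $\mathfrak{S}_3$ is $\mathfrak{S}_3(c_1c_2c_1)^{-1}$, and $c_1c_2c_1z=z$. Hence $\langle f(t),u\rangle=\langle\mathfrak{S}_3t,z\rangle$, which proves (2).

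The morphism $fe$ preserves $V$ and $W$, so it is a scalar on each of them. For a unit vector $u$ in one of them, the scalar is
\begin{equation*}
\langle z,\mathfrak{S}_3z\rangle=6\|pz\|^2=6\|py\|^2-6\|p_0y\|^2=2N+4\,\mathrm{Re}\langle\zeta\otimes u,u\otimes\zeta\rangle-6\|p_0y\|^2.
\end{equation*}
If $u\in W$, the middle term vanishes, and so $0\leq\mu(W)\leq2N$. Furthermore $\mu(W)=0$ if and only if $e(W)=0$, that is, $c^2=\id$ on $V\otimes W$. For $w\in W$ of group degree $g$ we have $c^2(x_a\otimes w)=(aga)\cdot x_a\otimes a\cdot w$. So this condition means that $g$ is central, hence $g=1$, and that $w$ is invariant.

Now take $u=x_b$, so that the middle term is $4$. The $s_i$ permute the basis $X^3$, and $y$ is the sum of the triples $(a,a,b)$. The triple $(b,b,b)$ is fixed. Each of the $\binom{n-2}2$ transpositions $a$ disjoint from $b$ gives an orbit of size $3$. In each of the $n-2$ symmetric groups on three letters containing $b$, the eight non-constant triples with product $b$ form one orbit, which contains two summands of $y$. Therefore
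\begin{equation*}
\|p_0y\|^2=1+\tfrac13\tbinom{n-2}2+\tfrac48(n-2).
\end{equation*}
As $N=1+\binom{n-2}2+2(n-2)$, the scalar is $n-2$.
\end{proof}

\begin{lemma}\label{lem:descend}
The maps $e$ and $f$ induce morphisms $e,f:E\to E$ which preserve $J$. The first is a derivation satisfying \eqref{form:prime}, and the second satisfies \eqref{form:fprod}.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:three}, $e$ restricts to a derivation of $\B$. Lift $e|_V$ to a morphism $V\to T_3$ and extend it to a derivation of $T$. This derivation preserves $I$. It sends $I_2$ into $I_4$, which lies in $(I_2)$ by \eqref{form:low}, and so it descends to $E$. Both sides of \eqref{form:Deltae} define derivations $E\to E\otimes E$ along $\Delta$. They agree on $V$ by \eqref{form:low}. Hence \eqref{form:Deltae} and \eqref{form:prime} hold in $E$.

The ideal $(I_2)$ is stable under the $\ell_a$ and the $r_a$, and $f(I_2)=0$. By \eqref{form:fprod}, $f$ descends to $E$. We know that $f(I_3)=0$. For $u\in I_m$ with $m>3$, induction gives
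\begin{equation*}
\Delta_{1,m-3}f(u)=(f\otimes\id)\Delta_{3,m-3}u+(\id\otimes f)\Delta_{1,m-1}u\in V\otimes I_{m-3}.
\end{equation*}
Thus $f(u)\in I$, and $f$ preserves $J$.
\end{proof}

\begin{proposition}\label{pro:comm}
For $u\in E_d$ of group degree $g$ we have
\begin{equation*}
(fe-ef)(u)=(n-6)d\,u+\Theta(u),
\end{equation*}
where
\begin{equation*}
\Theta(u)=\sum_a\big(x_a(a\cdot r_a(u))+r_a(u)x_a+x_a\ell_a(u)-\ell_a(u)(g^{-1}\cdot x_a)\big).
\end{equation*}
In particular $(fe-ef)(u)\equiv(n-6)d\,u$ modulo $J'$ for $u\in J_d$.
\end{proposition}

\begin{proof}
For a linear map $\psi:E\to E$ write $\partial\psi(u,v)=\psi(uv)-\psi(u)v-u\psi(v)$. By \eqref{form:fprod},
\begin{align*}
\partial(fe-ef)(u,v)&=\Omega(eu,v)+\Omega(u,ev)-e\Omega(u,v)\\
&=\sum_a\big(r'_a(u)(a\cdot r_a(v))+r_a(u)(a\cdot r'_a(v))\big)\\
&\quad+\sum_a\big(\ell'_{x_a}(u)\,\ell_{g^{-1}\cdot x_a}(v)+\ell_a(u)\,\ell'_{g^{-1}\cdot x_a}(v)\big).
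\end{align*}
Let $\Theta_1,\dots,\Theta_4$ be the four terms of $\Theta$, signs included, and let $v$ have group degree $h$. From \eqref{form:leibniz} and the invariance of $\zeta$ we obtain
\begin{align*}
\partial\Theta_1(u,v)&=\textstyle\sum_a\big(x_a(a\cdot u)-ux_a\big)(a\cdot r_a(v)),\\
\partial\Theta_2(u,v)&=\textstyle\sum_ar_a(u)\big((a\cdot v)x_a-x_av\big),\\
\partial\Theta_3(u,v)&=\textstyle\sum_a\big(x_au-u(g^{-1}\cdot x_a)\big)\ell_{g^{-1}\cdot x_a}(v),\\
\partial\Theta_4(u,v)&=\textstyle\sum_a\ell_a(u)\big((g^{-1}\cdot x_a)v-v(h^{-1}g^{-1}\cdot x_a)\big).
\end{align*}
By \eqref{form:prime} these are the four terms above, in the same order. Hence $fe-ef-\Theta$ is a derivation. On $V$ we have $fe=n-2$, $ef=0$ and $\Theta=4$. So this derivation acts on $E_d$ as $(n-6)d$. Finally $\Theta(J)\subseteq J'$, since $J$ is stable under the $\ell_a$ and the $r_a$.
\end{proof}

\section{Raising the degree of a relation}\label{sec:4}

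The map $f$ need not preserve $J'$. We now use Theorem \ref{thm:pure} to correct it. For a simple object $W$, let $\mathcal{R}_d(W)$ be the space of morphisms $\lambda:J_d\to W$ which vanish on $J'_d$. Thus $\mathcal{R}_d(W)=\mathrm{Hom}_{\Y}(Q_d,W)$ for $d\geq3$, and $\mathcal{R}_d(W)=0$ for $d\leq4$.

Put $M_k=\bigoplus_{i+j=k}V^{\otimes i}\otimes W\otimes V^{\otimes j}\subseteq C(U)$, so that $M_k=0$ for $k<0$. Then $M=\bigoplus_kM_k$ is an $E$-bimodule, through $E\to\B\subseteq C(U)$, and it is stable under $e$. On $M$ the operators $\ell_a$ and $r_a$ delete a first, respectively last, letter $x_a$. Hence their common kernel is $M_0=W$.

\begin{lemma}\label{lem:phi}
Let $\lambda\in\mathcal{R}_d(W)$. There is a unique morphism $\varphi_\lambda:J\to M$ which sends $J_{d+k}$ to $M_k$ for all $k\in\mathbb{Z}$, equals $\lambda$ on $J_d$, and commutes with all the $\ell_a$ and $r_a$. It is a map of $E$-bimodules. Moreover $\lambda e\in\mathcal{R}_{d-2}(W)$ and
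\begin{equation}\label{form:phie}
\varphi_\lambda e-e\varphi_\lambda=\varphi_{\lambda e}.
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness follows by induction on $k$ from the description of the common kernel. By coassociativity the $\ell_a$ commute with the $r_b$. So we can take
\begin{equation*}
\varphi_\lambda(u)=\sum x_{a_1}\otimes\dots\otimes x_{a_i}\otimes\lambda(\ell_{a_i}\cdots\ell_{a_1}r_{b_1}\cdots r_{b_j}u)\otimes x_{b_1}\otimes\dots\otimes x_{b_j}
\end{equation*}
for $u\in J_{d+k}$, summing over $i+j=k$ and over all letters.

Let $x\in V$ and $u\in J_{d+k}$. The element $\varphi_\lambda(xu)-x\varphi_\lambda(u)$ of $M_{k+1}$ is zero for $k<0$, because $\lambda$ vanishes on $J'_d$. For $k\geq0$ it is killed by all the $\ell_a$ and $r_a$, by \eqref{form:leibniz} and induction, and so it is zero again. Right multiplication is handled in the same way.

The derivation $e$ preserves $J'$, whence $\lambda e\in\mathcal{R}_{d-2}(W)$. Being a bimodule morphism, $\varphi_\lambda$ commutes with the operators \eqref{form:prime}. Thus $\varphi_\lambda e-e\varphi_\lambda$ commutes with the $\ell_a$ and $r_a$. It equals $\lambda e$ on $J_{d-2}$, and uniqueness gives \eqref{form:phie}.
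\end{proof}

\begin{theorem}\label{thm:sl2}
For every simple $W\in\Y$ there are linear maps
\begin{equation*}
\EE:\mathcal{R}_d(W)\to\mathcal{R}_{d-2}(W),\qquad\FF:\mathcal{R}_d(W)\to\mathcal{R}_{d+2}(W)
\end{equation*}
such that
\begin{equation}\label{form:sl2}
\EE\FF-\FF\EE=(n-6)d-\mu(W)\qquad\text{on }\mathcal{R}_d(W).
\end{equation}
Moreover, for $\lambda\in\mathcal{R}_d(W)$, the morphism $\FF\lambda$ factors through $\overline{Q}_{d+2}$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:three}, $f$ defines a morphism $M_2\cap\B(U)\to W$. Using semisimplicity, we extend it once and for all to a morphism $f_W:M_2\to W$. Set
\begin{equation*}
\EE\lambda=\lambda e,\qquad\FF\lambda=\lambda f-f_W\varphi_\lambda:J_{d+2}\to W.
\end{equation*}

We check that $\FF\lambda$ vanishes on $J'_{d+2}$; we may assume $d\geq5$. Let $u\in J_{d+1}$. By Theorem \ref{thm:pure} we can write $u=u'+u''$, where $u''\in J'$ and all the $\ell_a(u')$ and $r_a(u')$ lie in $J'$. Then $\varphi_\lambda(u')=0$, so that
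\begin{equation*}
\varphi_\lambda(u)=\varphi_\lambda(u'')\in VW+WV\subseteq\B(U)_2.
\end{equation*}
Hence, for $x\in V$, the element $\varphi_\lambda(xu)=x\varphi_\lambda(u)$ lies in $\B(U)_3$, where $f_W$ agrees with $f$. The operator $\Omega(x,-)$ is built from the skew derivations and the Yetter--Drinfeld structure, so it commutes with $\varphi_\lambda$. By \eqref{form:fprod} we get
\begin{equation*}
f_W\varphi_\lambda(xu)=\Omega(x,\varphi_\lambda(u))=\lambda\Omega(x,u)=\lambda\big(f(xu)-xf(u)\big)=\lambda f(xu).
\end{equation*}
The same computation applies to $ux$. Thus $\FF\lambda\in\mathcal{R}_{d+2}(W)$.

On $J_d$, formula \eqref{form:phie} and Lemma \ref{lem:three} give
\begin{align*}
\EE\FF\lambda&=\lambda fe-f_W\varphi_\lambda e=\lambda fe-\mu(W)\lambda-f_W\varphi_{\lambda e},\\
\FF\EE\lambda&=\lambda ef-f_W\varphi_{\lambda e}.
\end{align*}
Subtracting and applying Proposition \ref{pro:comm}, we obtain \eqref{form:sl2}. Finally, a primitive element of $T_{d+2}$ is killed by $f$ and by all the skew derivations. So its image in $J$ is killed by $\FF\lambda$.
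\end{proof}

For $n\neq6$, relation \eqref{form:sl2} is, after rescaling, that of $\mathfrak{sl}_2$. For $n=6$ it is the Heisenberg relation.

\begin{corollary}\label{coro:raise}
Assume that $\mathcal{R}_d(W)\neq0$, and that
\begin{equation*}
(n-6)(d+d')\neq2\mu(W)\qquad\text{for all }d'\text{ with }\mathcal{R}_{d'}(W)\neq0.
\end{equation*}
Then $\FF$ is injective on $\mathcal{R}_d(W)$. In particular $\mathcal{R}_{d+2}(W)\neq0$ and $\overline{Q}_{d+2}\neq0$.
\end{corollary}

\begin{proof}
Suppose $\FF\lambda=0$ with $\lambda\neq0$. Let $k\geq1$ be minimal with $\EE^k\lambda=0$, and put $d'=d-2k+2$. Then $0\neq\EE^{k-1}\lambda\in\mathcal{R}_{d'}(W)$. Applying \eqref{form:sl2} in the degrees $d,d-2,\dots,d'$, we find
\begin{equation*}
0=\FF\EE^k\lambda=-\tfrac k2\big((n-6)(d+d')-2\mu(W)\big)\EE^{k-1}\lambda,
\end{equation*}
against the assumption.
\end{proof}

By \cite[Theorem 1.1]{Zh}, for $n=6$ the Fomin--Kirillov algebra has a non-zero primitive element of degree $14$. This element vanishes in the Nichols algebra. In view of Remark \ref{rem:twist}, there is a least $d_0\geq3$ such that $Q_{d_0}\neq0$ for $n=6$, and $d_0\leq14$.

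\begin{theorem}\label{thm:main}
Let $n\geq7$. Then $\overline{Q}_{d_0+2k}\neq0$ for every $k\geq1$. Consequently:
\begin{enumerate}
\item the Nichols algebra $\B_n$ is not finitely presented;
\item the kernel of $\mathbf{T}V/(\ker\boldsymbol{\gamma}V)\to\B_n$ is not finitely generated, and in particular $V$ has combinatorial rank greater than one.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:support}, it is enough to prove the first assertion either for $n=6$ or for $n=7$. Take $n=6$ and let $W$ be a simple summand of $Q_{d_0}$.

If $W$ is not trivial, then $\mu(W)\neq0=n-6$ by Lemma \ref{lem:three}. So Corollary \ref{coro:raise} applies successively to $d=d_0,d_0+2,\dots$.

If $W$ is trivial, then $Q_{d_0}^{\{1,\dots,6\}}$ contains a non-zero $\Sy_6$-invariant element of group degree $1$. Pass to $n=7$. The seven translates of this element lie in different summands $Q_{d_0}^b$, so their sum is a non-zero $\Sy_7$-invariant of group degree $1$. Thus $\mathcal{R}_{d_0}(\C)\neq0$ for the trivial object $\C$. Now $\mu(\C)=0\neq n-6$, and Corollary \ref{coro:raise} again applies to $d=d_0,d_0+2,\dots$.
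\end{proof}

For a Weyl group, Bazlov \cite{Ba} considers the Nichols algebra of the module spanned by $x_\alpha=-x_{-\alpha}$, where $\alpha$ runs over the roots, $x_\alpha$ has degree $s_\alpha$, and $w\cdot x_\alpha=x_{w\alpha}$.

\begin{corollary}\label{coro:weyl}
For an irreducible Weyl group of rank at least seven, this Nichols algebra is not finitely presented.
\end{corollary}

\begin{proof}
The root system has a subsystem of type $A_6$, which spans the braided vector space $V'$ of Remark \ref{rem:twist} with $n=7$. The braid groups permute, up to sign, the words in the letters of this subsystem. They also permute the remaining words up to sign, and these span an ideal. Hence the space of minimal relations of $\B(V')$ is a direct summand of that of the larger algebra.
\end{proof}

\begin{remark}
We do not know whether $\B_6$ is finitely presented. The proof of Theorem \ref{thm:main} shows that this can happen only if $Q_d$ is a sum of trivial objects for every $d\geq3$.
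\end{remark}

\section{Example on curves of genus ten}\label{sec:5}

We end with a geometric source of relations, which does not rely on \cite{Zh}. Let $H$ be a connected component of the cover defining $\mathcal{V}_d$. By the Riemann existence theorem, $H$ parametrizes covers of $\mathbb{P}^1$ of degree $n$, simply branched at $d$ points of $\C$, with sheets labelled near $\infty$. Here a point of the fibre $X^d$ is the tuple $(a_1,\dots,a_d)$ of local monodromies. The product $g=a_1\cdots a_d$ depends only on $H$, and its cycles correspond to the points over $\infty$.

\begin{proposition}\label{pro:forms}
If a smooth projective model of $H$ has a non-zero holomorphic $(d-2)$-form, then $Q_d$ has a non-zero element of group degree $g$.
\end{proposition}

\begin{proof}
Let $\widehat{H}$ be the normalization of $\Sigma_d$ in $H$. It is finite over $\Sigma_d$, so the direct image of its intersection complex is a summand of the part of $\IC_d$ of group degree $g$. By \eqref{form:contract} and Theorem \ref{thm:KS}, $IH^{d-2}(\widehat{H})$ is a summand of the corresponding part of $Q_d$.

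Choose a resolution $\widetilde{H}\to\widehat{H}$ which is an isomorphism over $H$, and a smooth compactification of $\widetilde{H}$. Holomorphic forms are birational invariants, so the given form defines a class in $H^{d-2}(\widetilde{H})$. Its restriction to $H$ is non-zero, because holomorphic forms on a smooth complete variety inject into the cohomology of any dense Zariski open subset \cite[\S3.2]{De}. By the decomposition theorem \cite{BBD}, the restriction $H^{d-2}(\widetilde{H})\to H^{d-2}(H)$ factors through $IH^{d-2}(\widehat{H})$. Hence the latter is non-zero.
\end{proof}

The next lemma is known: it is the computation behind \cite[Proposition 7.5]{FP}, see also \cite{FV,CH}. We recall it because we need a canonical form and not just a pluricanonical one.

\begin{lemma}\label{lem:M10}
A smooth projective model of $\mathcal{M}_{10,10}$ has a non-zero holomorphic form of top degree $37$.
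\end{lemma}

\begin{proof}
The Picard group of the stack $\overline{\mathcal{M}}_{10,10}$ is free on the standard classes $\lambda$, $\psi_i$, $\delta_{\mathrm{irr}}$, $\delta_{i:S}$, where $0\leq i\leq5$ in $\delta_{i:S}$, see \cite{AC}. Write $\psi=\sum\psi_i$. The canonical class of the coarse space is
\begin{equation*}
\kappa=13\lambda+\psi-2\delta_{\mathrm{irr}}-2\textstyle\sum\delta_{i:S}-\delta_{1:\emptyset},
\end{equation*}
see \cite[\S1]{FV}. By \cite[Theorem 5.4]{Lo} and \cite[Theorem 1.6]{FP}, there are effective divisors with classes
\begin{equation*}
D_1=-\lambda+\psi-\sum\binom{\big||S|-i\big|+1}{2}\delta_{i:S},\qquad D_2=7\lambda-\delta_{\mathrm{irr}}-\sum_{i\geq1}b_i\delta_{i:S},
\end{equation*}
where the $b_i\geq5$ are integers. The second is pulled back from the locus of curves lying on a $K3$ surface. In $\kappa-D_1-2D_2$ the coefficients of $\lambda$, $\psi$ and $\delta_{\mathrm{irr}}$ vanish. The coefficient of $\delta_{0:S}$ is $\binom{|S|+1}2-2\geq1$, and the remaining ones are at least $7$. So $\kappa$ is effective. The resulting canonical form on the smooth locus extends to a resolution by \cite[Theorem 2.5]{Lo}.
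\end{proof}

\begin{theorem}\label{thm:odd}
Let $n\geq11$. Then $Q_d\neq0$ for every odd $d\geq39$, and $\overline{Q}_d\neq0$ for every odd $d\geq41$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:support} we may take $n=11$. Consider the components $H$ with $d=39$, transitive monodromy and $g=(1\,2)$. The corresponding covers have $40$ simple branch points, including $\infty$, and so they have genus $10$. Their ten points over $\infty$ are ordered by the labelling. This defines morphisms $H\to\mathcal{M}_{10,10}$, and we claim that one of them is dominant.

Let $(\Gamma,p_1,\dots,p_{10})$ be a general pointed curve of genus $10$. Then $2p_1+p_2+\dots+p_{10}$ defines a general line bundle of degree $11$, hence a base point free pencil. Pairs consisting of a curve of genus $10$ and such a bundle depend on $37$ parameters, whereas covers with fewer than $40$ branch points depend on at most $39-3=36$. So the pencil is simply branched. Placing the given divisor over $\infty$ and labelling the sheets suitably, we get a preimage of the pointed curve. This proves the claim.

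Pull back the form of Lemma \ref{lem:M10} along a dominant map. By Proposition \ref{pro:forms}, $Q_{39}$ has a simple summand $W$ supported on the transpositions. By Lemma \ref{lem:support}, $\mathcal{R}_{d'}(W)\neq0$ forces $d'\geq6$. Since $N=55$, for $d\geq39$ we obtain
\begin{equation*}
(n-6)(d+d')\geq225>4N\geq2\mu(W).
\end{equation*}
Therefore Corollary \ref{coro:raise} applies successively to $d=39,41,\dots$.
\end{proof}

\end{document}
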